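\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}{\chi^{\mathrm{lin}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Corners of Gross--Pitaevskii vortex filaments]{Corners and the Talbot effect for\\ Gross--Pitaevskii vortex filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that the dynamics predicted by the binormal flow for filaments with corners takes place in a superfluid. We consider the 3D Gross--Pitaevskii equation in the limit of small vortex core, for arbitrary well-prepared data whose vortex line is a closed polygon. The corners may be as sharp as the core, and their angles do not depend on it. We prove that a corner of any angle is resolved at the scale $\sqrt t$. For small angles we determine the filament, with a relative error that is a power of the angle, also after the waves issued from different corners have met. As a consequence we obtain from the Gross--Pitaevskii equation the self-similar profile of a small corner and, for regular polygons with many sides, the Talbot effect and Riemann's non-differentiable function. The proofs rest on a law of motion for the limit vorticity that holds for all times and needs no regularity.
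\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this work we connect with a fluid equation the singular solutions of the binormal flow
\begin{equation}\label{bf}
\chi_t=\chi_s\wedge\chi_{ss}.
\end{equation}
Here $\chi(t,\cdot)$ is a curve of $\R^3$ parametrized by arclength, which represents a thin vortex filament. By Hasimoto's transformation \cite{Ha}, equation \eqref{bf} is equivalent to the focusing 1D cubic NLS, and a corner of the curve corresponds to a Dirac mass.

Much is known about corners for this model. Guti\'errez, Rivas and Vega \cite{GRV} showed that a corner is the trace at $t=0$ of the self-similar solution $\chi_a(t,s)=\sqrt t\,G_a(s/\sqrt t)$, of curvature $a/\sqrt t$ and torsion $s/2t$. Banica and Vega proved in \cite{BV1}, through a scattering theorem, that small perturbations of $\chi_a$ also become singular. They later solved the initial value problem for curves with a corner \cite{BV2} and for a class of infinite polygonal lines \cite{BV3}. When there are several corners, their waves interfere. After simulations by Jerrard and Smets \cite{JS1}, de la Hoz and Vega \cite{DV} found by formal and numerical arguments that a regular polygon becomes a skew polygon at each rational time, as in the Talbot effect of optics. They also found that the trajectory of a corner approaches Riemann's non-differentiable function when the number of sides grows. This last fact was proved in \cite{BV4} for families of open polygonal lines with angles tending to zero.

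The derivation of \eqref{bf} assumes that the radius of curvature is much larger than the core of the vortex, and this fails at a corner. It is therefore not clear that these phenomena belong to the fluid and not only to the model; see the discussion in \cite{DMV}. The question matters in particular for superfluids, where reconnections create corners at the scale of the core. We study it for the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\Lambda\,u_t+\Delta u+\frac1{\eps^2}(1-|u|^2)u=0,\qquad x\in\R^3,\quad\Lambda=|\log\eps|,
\end{equation}
where $\eps$ is the size of the core. This equation is globally well-posed for data of finite energy
$$E(u)=\int\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\eps^2}\,dx,$$
and the energy is conserved \cite{Ge}. The current and the vorticity of a solution $u_\eps$ are
$$j(u_\eps)=\Im(\overline u_\eps\nabla u_\eps),\qquad\omega_\eps=\frac1{2\pi}\curl j(u_\eps).$$

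Jerrard \cite{Je} proved that $\omega_\eps$ follows \eqref{bf} when the initial filament is a circle. For general data he obtained compactness, and a weak form of \eqref{bf} under the assumption that no length is lost. Jerrard and Smets \cite{JS2} treated nearly parallel filaments, whose slopes vanish with $\eps$. Recently del Pino, Juneman, Musso and Wei \cite{DJMW} constructed solutions of \eqref{GP} that follow any given smooth embedded closed solution of \eqref{bf}. For the Euler equations there is a conditional result by Jerrard and Seis \cite{JSe}. None of these results describes the evolution of a corner of fixed angle. One can round the corner first and then let $\eps$ tend to zero, but this removes the short waves that might destroy the filament.\\

We shall allow all data with the right energy. We call \emph{cycle} a vector measure $\Gamma=\tau|\Gamma|$ that is a countable sum of oriented closed Lipschitz curves of finite total length. We write $\Gamma(X)=\int X\cdot\tau\,d|\Gamma|$, and $\|\Gamma\|=|\Gamma|(\R^3)$ is its length. A family of solutions of \eqref{GP} is \emph{well-prepared} for a cycle $\Gamma_0$ of length $L$ if
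\begin{equation}\label{wp}
\omega_\eps(0)\longrightarrow\Gamma_0\ \text{ in }\mathcal D'(\R^3),\qquad\limsup_{\eps\to0}\frac{E(u_\eps)}{\pi\Lambda}\le L.
\end{equation}
We shall see that along subsequences $\omega_\eps(t)$ converges, for every $t$, to a cycle $\Gamma_t$ with $\|\Gamma_t\|\le L$. Any such family $(\Gamma_t)$ is called a \emph{limit vortex} issued from $\Gamma_0$. For a simple closed polygon $P$, an example of \eqref{wp} is
$$u_\eps(0,x)=\min\{1,\dist(x,P)/\eps\}\,e^{i\Omega(x)/2},$$
where $\Omega(x)$ is the signed solid angle under which $P$ is seen from $x$. Its corners are not rounded at all.

To state the results we need the first order approximation of \eqref{bf} around $P$. Let $\chi_0$ be the $L$-periodic arclength parametrization of $P$, with vertices $x_k=\chi_0(s_k)$, $k\in\Z$, and $s_{k+n}=s_k+L$. At $s_k$ the tangent $T_0$ turns by an angle $\theta_k\in(0,\pi)$. We complete $T_0$ into a direct orthonormal frame $(T_0,e_1,e_2)$, which is constant on each side and is rotated at $s_k$ around $T_0(s_k^-)\wedge T_0(s_k^+)$. We set $N_0=e_1+ie_2$, and we represent normal vectors by complex numbers through $\langle z,N\rangle=\Re(\overline zN)$. Let $\alpha_k$ be the complex number of modulus $\theta_k$ for which
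$$T_0(s_k^+)=\cos\theta_k\,T_0(s_k^-)+\frac{\sin\theta_k}{\theta_k}\langle\alpha_k,N_0(s_k^-)\rangle.$$
Then we define, with either value of $N_0$ at the vertices,
\begin{equation}\label{lin}
\lin(t,s)=\chi_0(s)+\Big\langle i\sum_{k\in\Z}\alpha_kW(t,s-s_k),\,N_0(s)\Big\rangle,\qquad
W(t,s)=\int_0^t\frac{e^{is^2/4t'}}{\sqrt{4\pi it'}}\,dt'.
\end{equation}

Our main result is the following one.

\begin{theorem}\label{main}
For every $K\ge1$ there are $\theta_*>0$ and $C$ with the following property. Let $P$ be a simple closed polygon with $n$ vertices and angles $\theta_k\le\theta\le\theta_*$, where $n\theta^2\le1$. Suppose that its sides have length at least $r$, and that non-adjacent sides are at distance at least $r$. Let $(\Gamma_t)$ be any limit vortex issued from $P$, and let $0\le t\le Kr^2$. Then $\Gamma_t$ is the sum of a simple closed curve $\gamma_t$ and of a cycle $\Gamma_t'$, with
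\begin{equation}\label{loss}
\|\Gamma'_t\|\le L-\|\gamma_t\|\le C\,\theta^{\frac12}\,r\sum_{k=1}^n\theta_k^2.
\end{equation}
Moreover, there is a continuous map $\sigma:\gamma_t\to\R/L\Z$ of degree one such that the errors on the sides,
$$\delta_k=\sup\big\{|x-\lin(t,\sigma(x))|\ :\ x\in\gamma_t,\ \sigma(x)\in[s_k,s_{k+1}]\big\},$$
satisfy
\begin{equation}\label{error}
\Big(\frac1n\sum_{k=1}^n\delta_k^2\Big)^{\frac12}\le C\,\theta^{\frac87}\,r.
\end{equation}
\end{theorem}

In time $r^2$ a corner of angle $\theta$ moves by a distance of order $\theta r$, so \eqref{error} is a relative error $\theta^{1/7}$. Rounding the corners at scale $r$ releases a length of order $r\sum\theta_k^2$. By \eqref{loss}, all of this length except a fraction $O(\theta^{1/2})$ stays on the filament in the form of waves, instead of going into sound or into other vortices. The condition $n\theta^2\le1$ holds when the angles are small and comparable and the total curvature is bounded.

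For regular polygons the sum in \eqref{lin} can be expressed in terms of
$$\Phi(t,s)=it+\sum_{m\in\Z\setminus\{0\}}\frac{1-e^{-im^2t}}{m^2}\,e^{ims}.$$

\begin{theorem}\label{talbot}
Let $P$ be the horizontal regular polygon with $n$ sides of length $2\pi$, oriented counterclockwise, with inner normal $\nu(s)$. Let $e_3$ be the vertical unit vector, let $0\le t\le K$, and let $n$ be large with respect to $K$. Suppose that the data in \eqref{wp} are invariant under the rotation of angle $2\pi/n$ that preserves $P$. Then for every limit vortex and every $x\in\gamma_t$ we have, with $s=\sigma(x)$,
\begin{equation}\label{riemann}
\big|\,n\,(x-\chi_0(s))-\Re\Phi(t,s)\,\nu(s)-\Im\Phi(t,s)\,e_3\big|\le C(K)\,n^{-\frac17}.
\end{equation}
Without the symmetry assumption, the left hand side is at most $n^{-1/14}$ on all the sides except a proportion $C(K)n^{-1/7}$ of them.
\end{theorem}

At a vertex, $\Phi(t,0)$ is the complex form of Riemann's function. Thus the height of the vortex there is
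$$\frac1n\Big(t+2\sum_{m\ge1}\frac{\sin m^2t}{m^2}+O(n^{-\frac17})\Big).$$
At a time $t=2\pi p/q$, with $p$ and $q$ coprime, the function $\Phi(t,\cdot)$ is piecewise affine, and
\begin{equation}\label{gauss}
\frac1{2\pi}\,\partial_s^2\Phi=-\sum_{k\in\Z}\delta(s-2\pi k)+\sum_{l\in\Z}\Big(\frac1q\sum_{m=1}^qe^{2\pi i\frac{lm-pm^2}q}\Big)\,\delta\Big(s-\frac{2\pi l}q\Big).
\end{equation}
The first sum cancels the initial corners and the second one creates new corners, given by Gauss sums. For odd $q$ the filament is therefore, to leading order, a skew polygon with $nq$ sides and angles $2\pi/(n\sqrt q)$. This is the Talbot effect of \cite{DV}.

For small times the corners do not interact yet, and taking $r=\sqrt t$ we find the self-similar solutions.

\begin{theorem}\label{selfsim}
Let $P$ be as in Theorem \ref{main} with $K=1$. There are $t_0(P)>0$ and rigid copies $\chi^k$ of $\chi_{a_k}$, with $a_k=\theta_k/(2\sqrt\pi)$ and with corner at $x_k$, such that for every limit vortex and $0<t\le t_0$,
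$$\Big(\frac1n\sum_{k=1}^n\ \sup_{x\in\gamma_t,\ |\sigma(x)-s_k|\le\sqrt t}|x-\chi^k(t,\sigma(x)-s_k)|^2\Big)^{\frac12}\le C\,\theta^{\frac87}\sqrt t.$$
Here $C$ is an absolute constant, and $\gamma_t$, $\sigma$ are given by Theorem \ref{main} with $r=\sqrt t$.
\end{theorem}

For large angles we do not obtain the profile, but we obtain the self-similar rate from both sides.

\begin{theorem}\label{large}
Let $P$ be any simple closed polygon. There are positive constants $c,C,t_0$, depending only on $P$, such that every limit vortex satisfies, for $0<t\le t_0$ and for each vertex $x_k$,
\begin{equation}\label{upper}
L-\|\Gamma_t\|+\int_{\R^3}\min\Big\{1,\frac{\dist(x,P)^2}t\Big\}\,d|\Gamma_t|\le C\sqrt t,
\end{equation}
\begin{equation}\label{lower}
\int_{B(x_k,C\sqrt t)}\min\Big\{1,\frac{\dist(x,P)^2}t\Big\}\,d|\Gamma_t|\ge c\sqrt t.
\end{equation}
\end{theorem}

All these results are deduced from one inequality. For a symmetric matrix $S$ we write $S[\xi]=S\xi\cdot\xi$, and $|S|$ is its operator norm. For a vector field $X$ we denote by $S_X$ the symmetric part of $D\curl X$.

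\begin{theorem}\label{law}
Let $u_\eps$ be well-prepared for a cycle $\Gamma_0$ of length $L$. Every sequence $\eps\to0$ has a subsequence along which $\omega_\eps(t)\to\Gamma_t$ in $\mathcal D'$ for all $t$. The $\Gamma_t$ form a weakly continuous family of cycles with $\|\Gamma_t\|\le L$. For all $t_1<t_2$ and $X\in C^2_c(\R\times\R^3;\R^3)$,
\begin{equation}\label{weak}
\Big|\,\Gamma_t(X(t))\Big|_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int\big(\partial_tX\cdot\tau-S_X[\tau]\big)\,d|\Gamma_t|\,dt\,\Big|\le4\int_{t_1}^{t_2}\|S_X(t)\|_{L^\infty}\big(L-\|\Gamma_t\|\big)\,dt.
\end{equation}
\end{theorem}

With zero on the right hand side, \eqref{weak} is the weak form of \eqref{bf} introduced in \cite{Je}. Formulations with a defect were studied in \cite{JS1} and \cite{ELS}. It is essential for us that the defect is linear in the lost length. The static estimates of Ginzburg--Landau theory \cite{JSo}, \cite{SS} control the error in the stress only by the square root of the excess energy, because the flow around a vortex can be made elliptic at a quadratic cost. Such a flow is not divergence free, and we remove it by averaging each length scale over its own time scale. We then prove a lower bound for anisotropic energies, similar in spirit to the line tension of dislocations \cite{CGO}.

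To pass from \eqref{weak} to polygons we use the relative length of Jerrard and Smets \cite{JS1}. It cannot be used with a solution that has corners, since its growth rate involves $\|\chi_{sss}\|_{L^\infty}$, which is infinite for $\chi_a$ at all times. We compare instead with the solution issued from the polygon rounded at a scale $h$, and we count the shorter waves as a defect. Their length is negligible if $h\ll\sqrt t$. Through the cubic NLS we show that the defect is amplified by a bounded factor if $h\ge\sqrt{\theta t}$. For small angles both conditions can be met.

\begin{remark}
For a fixed polygon we do not prove that the limit vortex is unique, nor that it solves \eqref{bf} exactly. The error in \eqref{error} is larger than the nonlinear corrections to \eqref{lin}, such as the logarithmic phase of \cite{BV1}, and we do not claim that the exponents are optimal. The description becomes exact when the angles tend to zero, as in \cite{BV4}. This limit is taken after $\eps\to0$.
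\end{remark}

In Section \S\ref{s:limit} we prove Theorem \ref{law}. Section \S\ref{s:small} is devoted to small angles, and contains the proofs of Theorems \ref{main}, \ref{talbot} and \ref{selfsim}. Theorem \ref{large} is proved in Section \S\ref{s:large}. The Appendix gives the pointwise computation behind the estimate of the relative length.

\section{The limit of the vorticity}\label{s:limit}

In \S\ref{ss:apriori} we approximate the vorticity by curves of bounded length, and we express in terms of these curves the current averaged in time. In \S\ref{ss:scale} we show that at most scales the curves look like isolated straight lines, which gives a lower bound for the energy. In \S\ref{ss:law} we deduce \eqref{weak}.

We use two classical facts. A weak limit of cycles of bounded length is a cycle; this is the Federer--Fleming closure theorem \cite[4.2.16]{Fe}. Also, every cycle can be written as $\Gamma=\sum\gamma_i$ with simple closed curves $\gamma_i$ and $|\Gamma|=\sum|\gamma_i|$; see \cite[4.2.25]{Fe} and \cite[Theorem 5.3]{BDP}.

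We write $u=u_\eps$, $j=j(u)$, and we fix $0<\beta<\frac13$. In this section $\eps$ is small, and the constants may depend on $L$, on $\beta$ and on the test functions, but not on $\eps$ or $t$.

\subsection{A-priori bounds}\label{ss:apriori}
The matrix $Q_\eps=\frac1{\pi\Lambda}\Re(\nabla u\otimes\nabla\overline u)$ is nonnegative. The conservation laws of mass, momentum and energy give
\begin{equation}\label{cons}
\Lambda\,\partial_t|u|^2=-2\dv j,\qquad\partial_t\omega_\eps=-\curl\dv Q_\eps,\qquad\int\tr Q_\eps(t)\,dx\le2L+o(1).
\end{equation}
We also have $\|1-|u|^2\|_{L^2}\le C\eps\Lambda^{1/2}$. Let $v=u/\max\{1,|u|\}$ and $\tilde\jmath=j(v)=j/\max\{1,|u|^2\}$. Then $|\nabla v|\le|\nabla u|$ and $|j-\tilde\jmath|\le|\nabla u|\,|1-|u|^2|$, and
\begin{equation}\label{trunc}
\tilde\jmath\otimes\tilde\jmath\le\pi\Lambda\,Q_\eps,\qquad\|j-\tilde\jmath\|_{L^1}\le C\eps\Lambda.
\end{equation}

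As in \cite{ABO}, we take a level set as vortex line. To bound its length we first regularize at a suitable scale.

\begin{lemma}\label{lines}
For each $t$ there are a finite union $\Sigma$ of smooth oriented closed curves and a field $g$ such that
$$\curl j(t)=2\pi\Sigma+\curl g,\qquad\|\Sigma\|\le C,\qquad\|g\|_{L^1}\le C\eps^{1-\beta}\Lambda.$$
\end{lemma}

\begin{proof}
Let $\eta_\rho$ be a nonnegative radial mollifier at scale $\rho$. By Plancherel's identity,
$$\int_0^\infty\frac{\|v-v*\eta_\rho\|_{L^2}^2}{\rho^2}\,\frac{d\rho}\rho\le C\|\nabla v\|_{L^2}^2\le C\Lambda.$$
The interval $[\eps^{1-\beta/2},\eps^{1-\beta}]$ has measure $\beta\Lambda/2$ for $d\rho/\rho$. Hence it contains a $\rho$ for which $w=v*\eta_\rho$ satisfies $\|v-w\|_{L^2}\le C\rho$. We have then
$$|w|\le1,\qquad|\nabla w|\le C/\rho,\qquad\|1-|w|\|_{L^2}\le C\rho.$$
So the set $\{|w|\le\frac12\}$ is compact, of volume at most $C\rho^2$. By the coarea formula,
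\begin{equation}\label{coarea}
\int_{|z|<1/2}\mathcal H^1(w^{-1}(z))\,dz\le\int_{\{|w|<1/2\}}|\nabla w|^2\le C.
\end{equation}

Next,
$$j(v)-j(w)=\Im\big((\overline v-\overline w)\nabla(v+w)\big)+\nabla\Im\big(\overline w(v-w)\big),$$
and the first term has $L^1$ norm at most $C\rho\Lambda^{1/2}$. Let $\zeta$ be a smooth function that vanishes on $[0,\frac58]$ and equals $1$ on $[\frac34,1]$. For a regular value $z$ of $w$ with $|z|<\frac12$ we set
$$g_z=j(w)-\Im\frac{\nabla w}{w-z}+\nabla\Big(\zeta(|w|)\arg\big(1-\frac zw\big)\Big).$$
Then $\curl j(w)=2\pi\Sigma_z+\curl g_z$, where $\Sigma_z$ is the curve $w^{-1}(z)$ with its natural orientation. On $\{|w|>\frac34\}$ we have $g_z=(|w|^2-1)\Im(\nabla w/w)$. It follows that everywhere
$$|g_z|\le C\,\frac{(1-|w|)\,|\nabla w|}{|w-z|},\qquad\text{so}\qquad\int_{|z|<1/2}\|g_z\|_{L^1}\,dz\le C\rho\Lambda^{\frac12}.$$
By this bound, \eqref{coarea} and Sard's theorem, there is a regular value with $\|\Sigma_z\|\le C$ and $\|g_z\|_{L^1}\le C\rho\Lambda^{1/2}$. In view of \eqref{trunc}, we can take $\Sigma=\Sigma_z$.
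\end{proof}

By the lemma, $\omega_\eps(t)$ is bounded in the dual of $C^1_c$. By \eqref{cons}, its action on a smooth test field is Lipschitz in $t$, uniformly in $\eps$. So along a subsequence $\omega_\eps(t)\to\Gamma_t$ for all $t$, and $\Gamma_t$ is weakly continuous. Each $\Gamma_t$ is also the limit of the curves $\Sigma$, hence it is a cycle. We may assume that $Q_\eps\,dx\,dt$ converges weakly to a measure $Q$ with values in the nonnegative matrices. By \eqref{cons}, the time marginal of $\tr Q$ is at most $2L\,dt$.

Now we separate the scales. Let
$$H_a=e^{a\Delta},\qquad D_a=a\Delta H_a,\qquad I=[\eps^{2-4\beta},\eps^{2\beta}],\qquad\text{so that}\quad\int_I\frac{da}a=2(1-3\beta)\Lambda.$$
For $a\in I$ we define
$$J_a(t)=\frac\Lambda a\int_t^{t+a/\Lambda}\tilde\jmath(t')\,dt'.$$
At the length scale $\sqrt a$, the time $a/\Lambda$ is long for sound and short for vortices. This is the content of the next lemma.

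\begin{lemma}\label{average}
Let $\Sigma$ be given by Lemma \ref{lines} at time $t$. For $a\in I$,
$$D_aJ_a(t)=-2\pi a\curl H_a\Sigma+R_1+R_2,\qquad\|R_1\|_{L^1}\le\frac{C\sqrt a}\Lambda,\quad\|R_2\|_{L^2}\le\frac C\Lambda.$$
\end{lemma}

\begin{proof}
Let $J$ be the average of $j$ on the same time interval. By \eqref{trunc}, $\|D_a(J_a-J)\|_{L^1}\le C\eps\Lambda$. We write
$$D_aJ=a\nabla H_a\dv J-a\curl H_a\curl J,$$
and we call $R_2$ the first term. By \eqref{cons},
$$R_2=-\frac{\Lambda^2}2\nabla H_a\big(|u(t+a/\Lambda)|^2-|u(t)|^2\big),\qquad\|R_2\|_{L^2}\le C\,\frac{\eps\Lambda^{5/2}}{\sqrt a}\le C\eps^{2\beta}\Lambda^{\frac52}.$$
Again by \eqref{cons}, $\curl J=2\pi\Sigma+\curl g-\curl\dv B$, where $B$ is a weighted time integral of $Q_\eps$ with $\|B\|_{L^1}\le Ca/\Lambda$. Since $\nabla^lH_a$ has norm $Ca^{-l/2}$ on $L^1$, the contributions of $g$ and of $B$ to $D_aJ$ are bounded in $L^1$ by $C\eps^{1-\beta}\Lambda$ and by $C\sqrt a/\Lambda$. We conclude by using $\sqrt a\ge\eps^{1-2\beta}$.
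\end{proof}

\subsection{A lower bound at most scales}\label{ss:scale}
We say that a pair $(A,p)$, formed by a nonnegative symmetric matrix and a vector, is \emph{admissible} if
$$|p\cdot\xi|\le\tr A-A[\xi]\quad\text{for all unit vectors }\xi.$$

\begin{prop}\label{scale}
Let $(A,p)$ be admissible and let $\varphi\in C_c^\infty(\R^3)$ be real. For every $t$,
$$\liminf_{\eps\to0}\ \frac4{\pi\Lambda}\int_I\int\varphi^2A[D_aJ_a(t)]\,dx\,\frac{da}a\ \ge\ (1-3\beta)\,\Gamma_t(\varphi^2p).$$
\end{prop}

\begin{proof}
We may assume $p\ne0$. We slice the space by the planes $\Pi_c=\{p\cdot x=c\}$, with the measure $m=\mathcal H^2/|p|$, so that $dx=dm\,dc$. Only a bounded interval of values of $c$ is relevant. For almost every $c$ the plane $\Pi_c$ is transversal to $\Sigma$, and we set
$$e(a,c)=\frac8\pi\int_{\Pi_c}\varphi^2A[D_aJ_a(t)]\,dm,\qquad q(c)=\sum_{x\in\Sigma\cap\Pi_c}\operatorname{sign}(p\cdot\tau(x))\,\varphi^2(x).$$
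We have $\int q\,dc=\Sigma(\varphi^2p)\to\Gamma_t(\varphi^2p)$. Moreover $q(c)$ is the integral of $\tau\cdot\nabla\varphi^2$ on $\Sigma\cap\{p\cdot x<c\}$, so $|q|\le C$. Since $e\ge0$, it is enough to show that $(q-e)_+\to0$ in measure, for the normalized measure $\frac{da}a\,dc$.

\medskip\noindent
\emph{Step 1: the good pairs.} Let $d_a=H_a|H_a\Sigma|-|H_{2a}\Sigma|\ge0$. Given a large $M$, we say that $(a,c)$ is good if:
\begin{itemize}
\item[(i)] $\Pi_c$ meets $\Sigma$ transversally, in at most $M$ points, and $|\Sigma|(\{|p\cdot x-c|\le R\})\le MR$ for all $R>0$;
\item[(ii)] no two points of $\Sigma\cap\Pi_c$ are at a distance lying in $[\sqrt a/\Lambda,\Lambda\sqrt a]$;
\item[(iii)] $\int_{\Pi_c}\big(a^{-1/2}|R_1|+|R_2|^2+d_a\big)\,dm\le\Lambda^{-1/2}$.
\end{itemize}
By the area formula and the weak type bound for the maximal function on the line, (i) fails on a set of measure at most $C/M$. When (i) holds, (ii) fails for a proportion at most $CM^2\Lambda^{-1}\log\Lambda$ of the scales. Finally, if $\ell(a)=\|H_a\Sigma\|_{L^1}\le\|\Sigma\|$, then
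$$\int_I\int d_a\,dx\,\frac{da}a=\int_I\big(\ell(a)-\ell(2a)\big)\frac{da}a\le\|\Sigma\|\log2.$$
Together with Lemma \ref{average}, this shows that the integral in (iii) has mean at most $C/\Lambda$. So the pairs that are not good have measure at most $C/M+o(1)$.

It remains to prove that, for fixed $M$ and along any sequence of good pairs with $\eps\to0$,
\begin{equation}\label{goal}
\liminf\,\big(e(a,c)-q(c)\big)\ge0.
\end{equation}
For this we may pass to subsequences. By (ii), the points of $\Sigma\cap\Pi_c$ form clusters of diameter less than $\sqrt a/\Lambda$, at mutual distances larger than $\Lambda\sqrt a$. We choose a point $z_i$ in each cluster, and we call $n_i\in\Z$ the sum of the signs of $p\cdot\tau$ on the cluster. We may assume that the number of clusters and the $n_i$ are constant, and that $\varphi^2(z_i)\to\lambda_i$. Then $q(c)\to\sum n_i\lambda_i$.

\medskip\noindent
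\emph{Step 2: blow-up at a cluster.} We fix a cluster with $n_i\neq0$, and we use the variable $y=(x-z_i)/\sqrt a$. By (i), the rescaled curves $\Sigma'$ satisfy
\begin{equation}\label{slab}
|\Sigma'|(\{|p\cdot y|\le R\})\le MR\quad\text{for all }R>0.
\end{equation}
So we may assume that they converge weakly to a divergence free measure $\Sigma_\infty$ with the same bound. By \eqref{slab}, the functions $H_1\Sigma'$ are bounded by $CM(1+|y|)$, and they converge locally uniformly with their derivatives. By (iii), the continuous function $H_1|H_1\Sigma_\infty|-|H_2\Sigma_\infty|$ vanishes on $\Pi_0=\{p\cdot y=0\}$. As the heat kernel is positive, the equality case of the triangle inequality shows that $H_1\Sigma_\infty$ is everywhere parallel to a fixed unit vector $\xi$. Since $H_1$ is injective on tempered distributions,
$$\Sigma_\infty=\mu\,\xi,\qquad\xi\cdot\nabla\mu=0,$$
for a scalar measure $\mu$.

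Let $f\in C_c^\infty(\R^3)$. The integral of $\tau\cdot\nabla f$ on $\Sigma'\cap\{p\cdot y<0\}$ is the signed sum of the values of $f$ on $\Sigma'\cap\Pi_0$, and this sum tends to $n_if(0)$. By \eqref{slab} there is no concentration on $\Pi_0$, so
\begin{equation}\label{flux}
\int_{\{p\cdot y<0\}}\xi\cdot\nabla f\,d\mu=n_if(0).
\end{equation}
If $p\cdot\xi=0$, then the restriction of $\mu$ to the half-space is invariant along $\xi$ and the left hand side vanishes, which contradicts $n_i\ne0$. So we can orient $\xi$ in order to have $p\cdot\xi>0$. In the coordinates $y=y'+s\xi$, with $y'\in\Pi_0$, we have $\mu=\mu_0\otimes ds$, and \eqref{flux} says that $\mu_0=n_i\delta_0$. Therefore $\Sigma_\infty$ is the line $\R\xi$ with multiplicity $n_i$.

\medskip\noindent
\emph{Step 3: the energy of a line.} We have $H_1\Sigma_\infty=n_iG\xi$, with $G(y)=\frac1{4\pi}e^{-|y\wedge\xi|^2/4}$. By Lemma \ref{average} and (iii),
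$$\sqrt a\,D_aJ_a(t,z_i+\sqrt a\,y)\longrightarrow-2\pi n_i\nabla G\wedge\xi\quad\text{in }L^1_{\mathrm{loc}}(\Pi_0).$$
The integral of $|\nabla G|^2$ on the plane $\xi^\perp$ is $1/(16\pi)$. By projecting $\Pi_0$ on this plane and using the rotational symmetry of $G$, we get
$$\frac8\pi\int_{\Pi_0}A[2\pi\nabla G\wedge\xi]\,dm=\frac{\tr A-A[\xi]}{p\cdot\xi}\ge1.$$
For fixed $R$ and small $\eps$, the discs of $\Pi_c$ of centers $z_i$ and radius $R\sqrt a$ are disjoint. We apply Fatou's lemma on each of them and then we let $R\to\infty$. This gives
$$\liminf e(a,c)\ge\sum n_i^2\lambda_i\ge\sum n_i\lambda_i,$$
which is \eqref{goal}.
\end{proof}

\subsection{The law of motion}\label{ss:law}

\begin{prop}\label{stress}
The measure $\mathcal R=Q-(\mathrm{Id}-\tau\otimes\tau)|\Gamma_t|\,dt$ satisfies $|S:\mathcal R|\le2|S|\tr\mathcal R$ for every continuous field $S$ of symmetric matrices.
\end{prop}

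\begin{proof}
Let $(A,p)$ be admissible. Since $\int_0^\infty\lambda e^{-2\lambda}d\lambda=\frac14$, Plancherel's identity gives
$$\int\varphi^2A[\tilde\jmath]\,dx=4\int_0^\infty\!\!\int A[D_a(\varphi\tilde\jmath)]\,dx\,\frac{da}a\ \ge\ 4\int_I\int\varphi^2A[D_a\tilde\jmath]\,dx\,\frac{da}a-C\eps^\beta\Lambda.$$
We have used that the commutator of $D_a$ and $\varphi$ has norm at most $C\sqrt a$ on $L^2$, and that $\|\tilde\jmath\|_{L^2}^2\le C\Lambda$. Let $0\le b\in C_c^\infty(\R)$. By Jensen's inequality in time,
$$\iint b\,\varphi^2A[D_a\tilde\jmath]\,dx\,dt\ge\iint b\,\varphi^2A[D_aJ_a]\,dx\,dt-Ca.$$
We combine these two bounds with \eqref{trunc}, Proposition \ref{scale} and Fatou's lemma in $t$, and we get
$$\int b\,\varphi^2\,A:dQ\ge(1-3\beta)\int b(t)\,\Gamma_t(\varphi^2p)\,dt.$$
Neither $Q$ nor $\Gamma_t$ depends on $\beta$. So $A:Q\ge p\cdot\tau\,|\Gamma_t|\,dt$ as measures.

We take densities with respect to $\tr Q+|\Gamma_t|\,dt$. By using a countable dense set of pairs, we see that at almost every point the inequality between the densities holds for all admissible pairs at once. At such a point we choose
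$$A=\mathrm{Id}\pm\tfrac12S,\quad|S|\le1,\qquad p=(\tr A+A[\tau])\,\tau-2A\tau,$$
where $\tau$ is any unit vector if the density of $|\Gamma_t|\,dt$ vanishes. For a unit vector $\xi$,
$$\tr A-A[\xi]-p\cdot\xi=\tfrac12(\tr A+A[\tau])\,|\xi-\tau|^2-A[\xi-\tau].$$
This is nonnegative, because the largest eigenvalue of $A$ is at most three times the smallest one. Changing $\xi$ into $-\xi$ we see that $(A,p)$ is admissible. Since $p\cdot\tau=A:(\mathrm{Id}-\tau\otimes\tau)$, the density of $\mathcal R$ satisfies $(\mathrm{Id}\pm\frac12S):\mathcal R\ge0$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
The measure $\tr\mathcal R$ is nonnegative, and its time marginal is at most $2(L-\|\Gamma_t\|)\,dt$. Hence $\|\Gamma_t\|\le L$ for almost every $t$, and for every $t$ by weak continuity. For smooth $X$ we pass to the limit in the second equation of \eqref{cons}:
$$\Gamma_t(X(t))\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\Gamma_t(\partial_tX)\,dt+\int_{(t_1,t_2)\times\R^3}S_X:dQ.$$
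As $S_X$ has zero trace, $S_X:Q=-S_X[\tau]\,|\Gamma_t|\,dt+S_X:\mathcal R$. Proposition \ref{stress} gives \eqref{weak}, which extends to $C^2$ fields by density.
\end{proof}

From now on we use only the properties stated in Theorem \ref{law}. They are invariant under the scaling $(t,x)\mapsto(\lambda^2t,\lambda x)$.

\section{Polygons with small angles}\label{s:small}

In \S\ref{ss:stab} we compare a limit vortex with a smooth solution of \eqref{bf}. In \S\ref{ss:round} we estimate the solution issued from a rounded polygon, and in \S\ref{ss:end} we choose the scale of rounding. By scaling we take $r=1$. The constants depend only on $K$.

\subsection{The relative length}\label{ss:stab}
Let $\chi$ be a smooth closed solution of \eqref{bf} on $[0,K]$, with tangent $T$ and length $L'$. We assume that $1\le L\le\frac32L'$, and that
\begin{equation}\label{H}
|T_s|\le1,\qquad|\chi(t,s_1)-\chi(t,s_2)|\ge\tfrac14\ \text{ if }\ \dist(s_1-s_2,L'\Z)\ge1.
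\end{equation}
Let $d=d(t,x)$ be the distance from $x$ to the curve. If $d<\frac18$, then $x$ has a unique nearest point $\chi(t,\pi(t,x))$. Indeed, two nearest points would bound an arc of length less than $1$, on which $|x-\chi|^2$ is strictly convex. Following \cite{JS1}, we define
\begin{equation}\label{X}
X(t,x)=f(d^2)\,T(t,\pi(t,x)),\qquad f(d^2)=(1-256\,d^2)_+^3,
\end{equation}
and
$$\mu_t=(1-X\cdot\tau)|\Gamma_t|,\qquad F(t)=L-\Gamma_t(X(t))=L-\|\Gamma_t\|+\mu_t(\R^3).$$
For a unit vector $\xi$ we have $1-X\cdot\xi=1$ if $d\ge\frac1{16}$, and otherwise
\begin{equation}\label{coercive}
1-X\cdot\xi=1-f+\tfrac12f\,|\xi-T|^2\ge c\,(d^2+|\xi-T|^2).
\end{equation}

\begin{lemma}\label{gronwall}
For $0\le t\le K$ we have $F(t)\le F(0)\exp\big(C+C\|T_{ss}\|_{L^\infty}\big)$.
\end{lemma}

\begin{proof}
The field $X$ satisfies, for all unit vectors $\xi$,
\begin{equation}\label{JS}
|\partial_tX\cdot\xi-S_X[\xi]|\le C(1+\|T_{ss}\|_{L^\infty})(1-X\cdot\xi),\qquad|S_X|\le C(1+\|T_{ss}\|_{L^\infty}).
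\end{equation}
This is the estimate of Jerrard and Smets \cite{JS1}; we prove it in the Appendix. It remains to use \eqref{weak} and Gronwall's lemma.
\end{proof}

\begin{lemma}\label{loop}
Let $\Gamma_t=\sum\gamma_i$ be a decomposition into simple closed curves with $|\Gamma_t|=\sum|\gamma_i|$. If $F(t)$ is smaller than an absolute constant, then one of these curves, $\gamma_t$, lies in $\{d<\frac1{32}\}$, has degree one under $\pi$, and satisfies
$$L-\|\gamma_t\|\le CF(t),\qquad d(t,x)^2\le C\mu_t\big(B(x,\tfrac14)\big)\quad\text{for }x\in\gamma_t.$$
\end{lemma}

\begin{proof}
We call cost of $\gamma_i$ the integral of $1-X\cdot\tau$ on it. The costs add up to $\mu_t(\R^3)\le F(t)$. By \eqref{coercive}, a curve that meets both $\{d<\frac1{64}\}$ and $\{d\ge\frac1{32}\}$ has a cost bounded from below, so there is none. A curve contained in $\{d\ge\frac1{64}\}$ has length at most $C$ times its cost.

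The remaining curves lie in $\{d<\frac1{32}\}$. There $\nabla\pi=gT$ with $\frac{16}{17}\le g\le\frac{16}{15}$, see \eqref{coord}. So the degree $n_i$ of such a curve is given by $n_iL'=\int_{\gamma_i}g\,T\cdot\tau$. If $n_i\le0$, then
$$\int_{\gamma_i}g\le\int_{\gamma_i}g\,(1-T\cdot\tau),$$
and again the length is at most $C$ times the cost. If $n_i\ge1$, the length is at least $\frac{15}{16}n_iL'$. Since $\|\Gamma_t\|\le\frac32L'$, there is at most one curve of positive degree, and its degree is one. All the others have total length at most $CF(t)$, while $\|\Gamma_t\|\ge L-F(t)$. So this curve $\gamma_t$ exists, and $L-\|\gamma_t\|\le CF(t)$.

Along $\gamma_t$ the derivative of $d$ is bounded by $|\tau-T|$, because $\nabla d\perp T$. The last estimate follows from \eqref{coercive} and from the embedding $H^1\subset L^\infty$ on the arc of length $\frac14$ that starts at $x$.
\end{proof}

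\subsection{The evolution of a rounded polygon}\label{ss:round}
Let $P$ be as in Theorem \ref{main}, and let $\theta^{1/2}\le h\le\theta^{2/7}$. We fix a smooth even function $\phi\ge0$, supported in $[-1,1]$ and of integral one, and we set $\phi_h=h^{-1}\phi(\cdot/h)$. The plane curve of curvature $\theta_k\phi_h$ is symmetric, and outside an arc of length $2h$ it consists of two half-lines whose directions differ by $\theta_k$. So we can use this arc to replace a neighborhood of $x_k$ in $P$. Doing so at all the vertices we get a smooth closed curve.

We denote by $s\mapsto s'$ the correspondence between the arclength parameters of $P$ and of the rounded curve, taken affine on the modified parts. Its slope lies in $[1-C\theta^2,1]$. Corresponding points are at distance $O(\theta h)$, and the parallel frames at these points differ by $O(\theta)$.

Let $\chi$ be the global smooth solution of \eqref{bf} issued from the rounded curve. In the parallel frame version of Hasimoto's transformation \cite{Ha}, \cite{Ko}, there are a frame $(T,N)$ and a function $\psi$, defined for $s\in\R$, such that
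\begin{equation}\label{frame}
T_s=\langle\psi,N\rangle,\quad N_s=-\psi T,\quad\chi_t=\langle i\psi,N\rangle,\quad N_t=-i\psi_sT+\tfrac i2|\psi|^2N,
\end{equation}
\begin{equation}\label{NLS}
i\psi_t+\psi_{ss}+\tfrac12|\psi|^2\psi=0,\qquad\psi(0)=\psi_0=\sum_{k\in\Z}\alpha_k\phi_h(\cdot-s_k').
\end{equation}
The function $\psi$ is smooth, and periodic up to a constant factor of modulus one.

\begin{lemma}\label{nls}
If $\theta_*$ is small enough, then for $0\le t\le K$,
$$|\psi|+h|\psi_s|\le C\,\frac\theta h,\qquad|\psi-e^{it\partial_s^2}\psi_0|\le C\,\frac{\theta^3}{h^4}.$$
\end{lemma}

\begin{proof}
For a Schwartz function $\eta$ and $t\ge0$, the explicit formula for the free evolution gives
\begin{equation}\label{disp}
|e^{it\partial_s^2}\eta(s)|\le C_\eta\,(1+t)^{-\frac12}\Big(1+\frac{|s|}{1+t}\Big)^{-2}.
\end{equation}
We rescale this bound and we sum over the points $s'_k$, which are $\frac12$-separated. For $0\le l\le3$ we obtain
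\begin{equation}\label{linbound}
h^l|\partial_s^le^{it\partial_s^2}\psi_0|\le\frac{C\theta}{\sqrt{h^2+t}}\Big(1+\frac{h^2+t}h\Big)\le C\,\frac\theta h.
\end{equation}

For the nonlinear term we use a modulation norm, as in \cite{BGOR}. Let $b\in C_c^\infty(-1,1)$ be even and real, with $\sum_mb(\cdot-m)=1$, and let
$$\|w\|_*=\sum_{m\in\Z}(1+|m|)\,\|b(-ih\partial_s-m)w\|_{L^\infty}.$$
This norm is invariant under conjugation, and by the addition of frequencies $\|w_1w_2\|_*\le C\|w_1\|_*\|w_2\|_*$. By Bernstein's inequalities,
$$c\,\big(\|w\|_{L^\infty}+h\|w_s\|_{L^\infty}\big)\le\|w\|_*\le C\sum_{l\le3}h^l\|\partial_s^lw\|_{L^\infty}.$$
By \eqref{disp} and Galilean invariance, $e^{it\partial_s^2}$ acts on each frequency block by convolution with a kernel of $L^1$ norm at most $C(1+t/h^2)^{1/2}\le C/h$. So Duhamel's formula gives
$$\|\psi(t)-e^{it\partial_s^2}\psi_0\|_*\le\frac Ch\sup_{0\le t'\le t}\|\psi(t')\|_*^3,$$
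while $\|e^{it\partial_s^2}\psi_0\|_*\le C\theta/h$ by \eqref{linbound}. Since $\theta^2/h^3\le\theta^{1/2}$ is small, a continuity argument gives $\|\psi(t)\|_*\le C\theta/h$ on $[0,K]$, and both estimates follow.
\end{proof}

Next we compare $\chi$ with \eqref{lin}. By definition $W(t)=\int_0^te^{it'\partial_s^2}\delta_0\,dt'$. It is even in $s$, and
\begin{equation}\label{W}
\partial_s^2\Big(\frac{|s|}2+iW(t,s)\Big)=\frac{e^{is^2/4t}}{\sqrt{4\pi it}},\qquad W(t,0)=\frac{2\sqrt t}{\sqrt{4\pi i}}.
\end{equation}
The Fresnel integral is bounded, so $W(t,\cdot)$ is Lipschitz, uniformly in $t$. An integration by parts in $t'$ gives $|W(t,s)|\le C(1+|s|)^{-2}$ for $0\le t\le K$.

\begin{lemma}\label{compare}
For $0\le t\le K$ and all $s$,
$$|\chi(t,s')-\lin(t,s)|\le C\Big(\theta h^{\frac12}+\frac{\theta^2}{h^3}\Big).$$
\end{lemma}

\begin{proof}
By \eqref{frame} and Lemma \ref{nls}, $|N(t)-N(0)|\le C\theta/h^2$. In the identity $\chi(t)=\chi(0)+\int_0^t\langle i\psi,N\rangle\,dt'$ we replace $N$ by $N(0)$, and $\psi$ by the free evolution of $\psi_0$. We get
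$$\chi(t,s')=\chi(0,s')+\Big\langle i\sum_k\alpha_k\,(W(t)*\phi_h)(s'-s_k'),\,N(0,s')\Big\rangle+O\Big(\frac{\theta^2}{h^3}\Big).$$
The properties of $W$ and of the map $s\mapsto s'$ give
$$|(W(t)*\phi_h)(s'-s_k')-W(t,s-s_k)|\le C\min\big\{h+\theta^2|s-s_k|,\ (1+|s-s_k|)^{-2}\big\}.$$
We use the first bound if $|s-s_k|\le h^{-1/2}$ and the second one otherwise. The sum in $k$ is then at most $Ch^{1/2}$. Finally, replacing $\chi(0,s')$ by $\chi_0(s)$ and $N(0,s')$ by $N_0(s)$ gives errors $O(\theta h)$ and $O(\theta^2)$.
\end{proof}

\subsection{The shape of the filament}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{frame}, Lemma \ref{nls} and $h\ge\theta^{1/2}$,
$$|T_s|+|\chi(t,s')-\chi_0(s)|\le C\theta^{\frac12},\qquad|T_{ss}|\le|\psi_s|+|\psi|^2\le C.$$
Two points of $P$ at distance at least $1$ along $P$ are at distance at least $\cos(\theta/2)$ in space. So the assumptions of \S\ref{ss:stab} hold for small $\theta_*$.

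At time zero, $1-X\cdot\tau$ vanishes on $P$ except on a part of length $O(h)$ around each $x_k$. On this part $d\le C\theta_kh$ and $|\tau-T|\le\theta_k$. Hence Lemma \ref{gronwall} gives
\begin{equation}\label{F}
F(t)\le CF(0)\le Ch\sum_{k=1}^n\theta_k^2.
\end{equation}
As $n\theta^2\le1$, this is small and Lemma \ref{loop} applies. We fix the decomposition of $\Gamma_t$. Then $\gamma_t$ does not depend on $h$, since it is the only curve of length larger than $L/2$. The choice $h=\theta^{1/2}$ gives \eqref{loss}.

Now we take $h=\theta^{2/7}$. For $x\in\gamma_t$ we define $\sigma(x)$ as the parameter $s$ such that $s'=\pi(t,x)$. Let $U_k$ be the open $\frac12$-neighborhood of the side $[x_k,x_{k+1}]$. If $\sigma(x)\in[s_k,s_{k+1}]$, then $B(x,\frac14)\subset U_k$. By Lemmas \ref{loop} and \ref{compare},
\begin{equation}\label{local}
\delta_k\le C\mu_t(U_k)^{\frac12}+C\theta^{\frac87}.
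\end{equation}
The neighborhoods of non-adjacent sides are disjoint. So by \eqref{F},
$$\sum_{k=1}^n\mu_t(U_k)\le3F(t)\le Cn\,\theta^{\frac{16}7},$$
and \eqref{error} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{talbot}]
We apply Theorem \ref{main} with $r=1$, $N_0=\nu+ie_3$ and $\alpha_k=\theta=2\pi/n$. The Fourier transform of $W(t)$ is $(1-e^{-it\xi^2})/(i\xi^2)$. By Poisson's formula,
$$i\theta\sum_{k\in\Z}W(t,s-2\pi k)=\frac1n\,\Phi(t,s).$$
So on the $k$-th side the left hand side of \eqref{riemann} is at most $n\delta_k$. The statement for general data follows from \eqref{error} and Chebyshev's inequality.

If the data are symmetric, then by uniqueness so are $u_\eps(t)$ and $\chi(t)$, and therefore also $\Gamma_t$ and $\mu_t$. All the $\mu_t(U_k)$ are then equal, and \eqref{local} gives $\delta_k\le C\theta^{8/7}$ for each $k$.
\end{proof}

Formula \eqref{gauss} is obtained by splitting the series of $\partial_s^2\Phi$ according to the class of $m$ modulo $q$, and using Poisson's formula again.

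\begin{proof}[Proof of Theorem \ref{selfsim}]
We apply Theorem \ref{main} with $r=\sqrt t$, and we rescale to $t=r=1$. If $t_0$ is small, the sides have now length at least $\theta^{-1/2}$. For $|s|\le1$, the corners other than $s_k$ contribute then $O(\theta^2)$ to $\lin(1,s_k+s)$. Let $(T^k,N^k)$ be the frame obtained from the one at $s_k^-$ by half of the rotation at $x_k$. We have
$$\lin(1,s_k+s)=x_k+sT^k+\Big\langle\alpha_k\Big(\frac{|s|}2+iW(1,s)\Big),N^k\Big\rangle+O(\theta^2).$$
Multiplying $\alpha_k$ and $N^k$ by the same phase, we may assume that $\alpha_k=a_k\sqrt{4\pi i}$. By \eqref{W}, the complex number in the bracket is
\begin{equation}\label{profile}
2ia_k+\int_0^s(s-\rho)\,a_ke^{i\rho^2/4}\,d\rho.
\end{equation}
On the other hand, $G_a$ solves the first two equations of \eqref{frame} with $\psi=ae^{is^2/4}$, and \eqref{bf} at $s=0$ gives $G_a(0)=\langle2ia,N(0)\rangle$. On $|s|\le1$ its frame varies by $O(a)$. Let $\chi^k$ be the copy of $\chi_{a_k}$ with center $x_k$ and with frame $(T^k,N^k)$ at $s=0$. By Taylor's formula and \eqref{profile}, $\chi^k(1,s)=\lin(1,s_k+s)+O(\theta^2)$ for $|s|\le1$. So the $k$-th supremum in the statement is at most $\delta_{k-1}+\delta_k+C\theta^2$, and we conclude by \eqref{error}.
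\end{proof}

\section{Corners of arbitrary angle}\label{s:large}

In this section we prove Theorem \ref{large}. The upper bound comes from a comparison with the sides of $P$, which are stationary solutions of \eqref{bf}. The lower bound comes from the tension that the two sides exert at a corner. The constants depend on $P$.

\subsection{The upper bound}
Near a side of direction $e$ we use coordinates $(z,y)$, with $z$ along the side and $y\perp e$. For small $\rho$ we consider the field
$$\zeta(z)\,f(|y|^2)\,e,\qquad f(|y|^2)=\big(1-|y|^2/\rho^2\big)_+^3.$$
Here $0\le\zeta\le1$ is a cut-off at scale $\rho$. It is supported in the side at distance at least $C_1\rho$ from its ends, and it equals $1$ at distance at least $2C_1\rho$ from them. We fix $C_1\ge1$, depending on the angles, so that the fields of different sides have disjoint supports. Let $X^\rho$ be their sum. On each support $\curl X^\rho=2\zeta f'\,y\wedge e$, so for a unit vector $\xi$,
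$$S_{X^\rho}[\xi]=2\,\big(\xi\cdot\nabla(\zeta f')\big)\,(y\wedge e)\cdot\xi.$$
Therefore $|S_{X^\rho}|\le C\rho^{-2}$, and on each support
$$|S_{X^\rho}[\xi]|\le\frac C{\rho^3}\,|y|\,|\xi-e|\le\frac C{\rho^2}\Big(\frac{|y|^2}{\rho^2}+|\xi-e|^2\Big)\le\frac C{\rho^2}\,(1-X^\rho\cdot\xi).$$
Since $L-\Gamma_0(X^\rho)\le C\rho$, inequality \eqref{weak} and Gronwall's lemma give
\begin{equation}\label{static}
L-\|\Gamma_t\|+\int(1-X^\rho\cdot\tau)\,d|\Gamma_t|\le C\rho\qquad\text{for }0\le t\le\rho^2.
\end{equation}
We have $1-|X^\rho|\ge\min\{1,\dist(x,P)^2/\rho^2\}$, so the choice $\rho=\sqrt t$ gives \eqref{upper}. As $X^\rho$ vanishes on $B(x_k,\rho)$, we also get
\begin{equation}\label{ball}
|\Gamma_t|(B(x_k,\rho))\le C\rho\qquad\text{for }0\le t\le\rho^2.
\end{equation}

\subsection{The lower bound}
We put the origin at $x_k$. Let $e^-$ and $e^+$ be the tangents before and after this vertex, and let $v=e^+-e^-\ne0$. We set $\lambda=R\sqrt t$, where $R$ is large and $t$ is small with respect to $R$. Let $\zeta$ be now a cut-off supported in $[0,1)$ and equal to $1$ on $[0,\frac12]$, and let
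$$Z(x)=\tfrac12\,\zeta(|x|/\lambda)\,v\wedge x.$$
Then $\Gamma_0(Z)=0$, and $\curl Z=v$ near the origin. The matrix $S=S_Z$ is supported in $\{\lambda/2\le|x|<\lambda\}$, and $|\nabla^lS|\le C_l\lambda^{-1-l}$.

We first replace $S[\tau]$ by a linear function of $\tau$. Let $e(x)$ be a field homogeneous of degree zero, smooth away from the origin, and equal to $e^\pm$ in a cone around the corresponding side. Let $V=2Se-S[e]\,e$. In the two cones,
$$S[\xi]-V\cdot\xi=S[\xi-e]-\tfrac12S[e]\,|\xi-e|^2\qquad\text{for }|\xi|=1.$$
For large $R$ the intersection of the supports of $S$ and of $X^{\sqrt t}$ lies in these cones. So everywhere
$$|S[\xi]-V\cdot\xi|\le\frac C\lambda\,(1-X^{\sqrt t}\cdot\xi).$$
By \eqref{static}, for $0\le t'\le t$ we get $\int S[\tau]\,d|\Gamma_{t'}|=\Gamma_{t'}(V)+O(1/R)$. By \eqref{weak} applied to $V$, together with \eqref{static} and \eqref{ball},
$$|\Gamma_{t'}(V)-\Gamma_0(V)|\le Ct\,\lambda^{-3}(\lambda+\sqrt t)\le C/R^2.$$
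Integrating along the two sides we find
$$\Gamma_0(V)=\int_P\tau\cdot\partial_s\curl Z\,ds=v\cdot e^--v\cdot e^+=-|v|^2.$$
Now \eqref{weak} applied to $Z$, and \eqref{static}, give
$$\Gamma_t(Z)=t\,\big(|v|^2+O(1/R)\big).$$
We fix $R$ so that $\Gamma_t(Z)\ge t|v|^2/2$.

On the two sides the field $v\wedge x$ is normal to $P$. So there is a function $G_0$, homogeneous of degree two and smooth away from the origin, such that $G_0=0$ and $\nabla G_0=\frac12v\wedge x$ on these sides. Let $G=\zeta(|x|/\lambda)G_0$. The field $Z-\nabla G$ is supported in $B(0,\lambda)$, vanishes on $P$, and has a bounded Lipschitz constant. Since $\Gamma_t(\nabla G)=0$, we obtain by \eqref{ball} and the Cauchy--Schwarz inequality
$$ct\le\int_{B(0,\lambda)}\dist(x,P)\,d|\Gamma_t|\le C\,t^{\frac34}\Big(\int_{B(0,\lambda)}\min\Big\{1,\frac{\dist(x,P)^2}t\Big\}\,d|\Gamma_t|\Big)^{\frac12}.$$
This is \eqref{lower}, and Theorem \ref{large} is proved.\qed

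\appendix
\section{The pointwise estimate for the relative length}

Here we verify \eqref{JS}, since we need its dependence on the curve. The computation is that of \cite{JS1}. It is enough to consider $d\le\frac1{16}$. We write $x=\chi(t,\pi)+y$ with $y\perp T$, and we set
$$\kappa=T_s,\qquad b=T\wedge\kappa=\chi_t,\qquad b_s=T\wedge\kappa_s=T_t,$$
all evaluated at $(t,\pi)$. By differentiating $y\cdot T=0$ and $d^2=|y|^2$ we get
\begin{equation}\label{coord}
\nabla\pi=gT,\quad\partial_t\pi=g\,y\cdot b_s,\quad\nabla d^2=2y,\quad\partial_td^2=-2y\cdot b,\qquad g=\frac1{1-\kappa\cdot y}.
\end{equation}
So the field \eqref{X} has $\curl X=2f'\,y\wedge T+fg\,b$. Let $\xi$ be a unit vector and $\xi_T=\xi\cdot T$. Using $y\wedge\kappa=-(y\cdot b)\,T$, we obtain
\begin{align*}
\partial_tX\cdot\xi={}&-2f'\,\xi_T\,(y\cdot b)+f\,(b_s\cdot\xi)+fg\,(y\cdot b_s)(\kappa\cdot\xi),\\
S_X[\xi]={}&-2f'g\,\xi_T^2\,(y\cdot b)+fg^2\xi_T\,(b_s\cdot\xi)+4f''(y\cdot\xi)\,(y\wedge T)\cdot\xi\\
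&+2f'g\,(y\cdot\xi)(b\cdot\xi)+fg^2\big(g\,\xi_T\,\kappa_s\cdot y+\kappa\cdot\xi\big)(b\cdot\xi).
\end{align*}
The second formula gives the bound for $|S_X|$.

Let $\eta=|y|+|\xi-T|$. The vectors $y$, $\kappa$, $b$ and $b_s$ are orthogonal to $T$, and $|\kappa|\le1$. So in each formula all the terms after the first two are bounded by $C(1+|\kappa_s|)\eta^2$. The first two terms contribute to $\partial_tX\cdot\xi-S_X[\xi]$ the quantity
$$-2f'\,\xi_T\,(y\cdot b)(1-g\xi_T)+f\,(b_s\cdot\xi)(1-g^2\xi_T).$$
It satisfies the same bound, because $|1-g|+|1-\xi_T|\le C\eta$. By \eqref{coercive} we have $\eta^2\le C(1-X\cdot\xi)$, and \eqref{JS} follows.

\end{document}
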